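# The infinitesimal Guo–Jacquet trace formula, orbit by orbit, with explicit coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decompose Li's infinitesimal Guo–Jacquet trace formula according to rational orbits. We express the contribution of every orbit, for every Schwartz function, by absolutely convergent weighted orbital integrals. All global coefficients are given by one closed formula in partial Dedekind zeta functions. The same proof computes the whole unipotent term of Arthur's trace formula for $GL_n$ and its inner forms.

## 1. Introduction

Let $F$ be a number field with adèle ring $\mathbb A$. We treat two cases together.

- **(GJ)** The setting of [Li]: a central simple $F$-algebra contains a quadratic extension $E$ of $F$. By [Li, §3.4] the algebra is $M_n(\Delta\oplus\Delta\tau)$. Here $\Delta$ is a division algebra with centre $E$, and $\tau$ normalizes $\Delta$, acts nontrivially on $E$, and satisfies $\tau^2\in\Delta$.
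- **(Lie)** $\Delta$ is a central division algebra over $F$, and $\tau=1$.

The $F$-group $H=H_n=GL_n(\Delta)$ acts by conjugation on $\mathfrak s=\mathfrak s_n=M_n(\Delta)\tau$. Put $\sigma=\mathrm{Ad}(\tau)|_\Delta$. The main theorem of [Li] is the identity
$$\sum_{\mathfrak o}J_{\mathfrak o}(f)=\sum_{\mathfrak o}J_{\mathfrak o}(\hat f),\qquad f\in\mathcal S(\mathfrak s(\mathbb A)),\tag{1}$$
where $\mathfrak o$ runs over the fibres of $\mathfrak s(F)\to(\mathfrak s/\!/H)(F)$. In case (Lie) it is due to Chaudouard [C1].

### 1.1. Previous results

In case (GJ), Li computes $J_{\mathfrak o}$ when $\mathfrak o$ is regular semisimple [Li, Theorem 9.2]. Chaudouard [C5] expands the nilpotent term by orbits when $\Delta=E$ and $f$ is weakly cuspidal. Under a further support condition he expresses the pieces by zeta integrals. For the companion symmetric spaces of involutions, Chaudouard and Li [CLi] reduce all geometric terms to nilpotent terms of infinitesimal trace formulas.

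For $GL_n$, Arthur [A3] proved that a fine expansion of the unipotent term exists; see [Lu] for Lie algebras. Its coefficients are bounded in [Ma]. Chaudouard found explicit formulas for rectangular partitions [C2] and integral formulas for partitions with distinct column lengths [C3]. For a restricted class of test functions he expressed the unipotent contributions by zeta functions and integrals of Eisenstein series [C4]. The recent preprint [W] treats $GL_4$. I know of no formula covering all orbits, even for $GL_n$.

### 1.2. Notation

Let $V_n=\Delta^n$, and let $|x|$ be the modulus of $x\in H$ acting on the adelic or local points of $V_n$. A maximal order $O\subset\Delta$ and positive involutions at infinity define the standard maximal compact subgroup $K$.

Standard parabolic subgroups $P=M_PN_P$ are block upper triangular. Let $\mathfrak u_P\subset\mathfrak s$ be the strictly block upper triangular part. The group $M_P$ acts on $\mathfrak u_P$ with the usual modulus $\delta_P$. For block diagonal $Y$ put
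$$f_P(Y)=\int_K\int_{\mathfrak u_P}f(k^{-1}(Y+U)k)\,dU\,dk .$$

We give $K$ volume $1$ and unipotent groups covolume $1$. A Haar measure on $H_1(\mathbb A)$ then determines one on each $H_n(\mathbb A)$ by the Iwasawa decomposition. We normalize the measure on $H(\mathbb A)^1=\ker|\cdot|$ by $dx=dx^1\,d\log|x|$. This changes the distributions of [Li] by one overall constant. Write $[H]^1=H(F)\backslash H(\mathbb A)^1$.

**Orbits.** Let $R=\Delta[X]$ be the skew polynomial ring with $dX=X\sigma(d)$. An element $Y=B\tau$ makes $V_n$ a right $R$-module by $\xi X=B\sigma(\xi)$. The $H(F)$-orbits are the isomorphism classes of these modules. Put $z=X^2\tau^2$ in case (GJ) and $z=X$ in case (Lie). This element is central and acts as $Y^2$, respectively $Y$.

For each monic irreducible $p\in F[z]$ there is one simple module $S_p$ killed by $p$ (see §2). The ring $R$ acts on it through $M_{e_p}(\Delta_p)$, with $\Delta_p$ a division algebra. For $p=z$ we have $S_p=\Delta_p=\Delta$ and $e_p=1$.

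Fix a $\Delta$-basis of each $S_p$. The *Jordan block* of length $k$ at $p$ is $S_p\otimes_F F[\varepsilon]/\varepsilon^k$. On it $X$ acts by $X\otimes(1+\varepsilon)$ if $p\ne z$, and by $\sigma\otimes\varepsilon$ if $p=z$.

A *type* is a finitely supported family $\alpha=(\lambda_p)$ of partitions. Let $Y_\alpha\in\mathfrak s_{n(\alpha)}(F)$ be the direct sum of the Jordan blocks of lengths $\lambda_{p,i}$, and let $\mathcal O_\alpha$ be its orbit. Types classify orbits. The nilpotent ones are those supported at $z$.

We add types part by part: $(\lambda+\mu)_i=\lambda_i+\mu_i$. They form the free commutative monoid on the *columns* $\rho$, that is, the partitions $(1^h)$ placed at a single $p$. Let $\alpha(\rho)$ be the multiplicity of $\rho$ in $\alpha$, and put $\ell(\alpha)=\sum_\rho\alpha(\rho)$.

### 1.3. Results

For $n(\alpha)=n$ put
$$k_{P,\alpha}(x)=\sum_Y\int_{\mathfrak u_P(\mathbb A)}f(x^{-1}(Y+U)x)\,dU .$$
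Here $Y=(Y_1,\dots,Y_r)$ runs over the rational block diagonal elements whose types add up to $\alpha$. Define $k^T_\alpha$ from the $k_{P,\alpha}$ by Arthur's alternating sum, recalled in (7).

**Theorem A.** *For every $T$ and every $f\in\mathcal S(\mathfrak s(\mathbb A))$, we have $\sum_\alpha\int_{[H]^1}|k_\alpha^T|<\infty$. The integral of $k^T_\alpha$ is a polynomial in $T$, and its value $J_\alpha(f)$ at $T=0$ is a tempered distribution. Moreover $J_{\mathfrak o}=\sum_{\mathcal O_\alpha\subset\mathfrak o}J_\alpha$, and*
$$\sum_\alpha J_\alpha(f)=\sum_\alpha J_\alpha(\hat f).$$

The main result computes every $J_\alpha$. Let $S$ be a finite set of places containing the archimedean ones. Let $1^S$ be the characteristic function of $\prod_{v\notin S}M_n(O_v)\tau$, and let $\mathcal O_{\alpha,S}$ be the $H(F_S)$-orbit of $Y_\alpha$.

**Coefficients.** If $\Delta_p$ has degree $d$ over its centre $L$, put
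$$\zeta_p(s)=\prod_{i=0}^{d-1}\zeta_L^S(ds-i),\qquad \zeta_p^*(1)=e_p^{-1}\operatorname*{Res}_{s=1}\zeta_p(s),\qquad \zeta^*_p(k)=\zeta_p(k)\quad(k\ge2).$$
With $\lambda'$ denoting the conjugate partition, set
$$C_\alpha(s)=\prod_p\ \prod_{(i,j)\in\lambda_p}\frac{\zeta_p\big(\lambda'_{p,j}-i+1+(\lambda_{p,i}-j+1)e_ps\big)}{\zeta_p^*(\lambda'_{p,j}-i+1)} .$$
Using formal monomials with $y^\alpha y^\beta=y^{\alpha+\beta}$, define numbers $a_\alpha$ by
$$\sum_{\alpha\neq0}a_\alpha y^\alpha=\operatorname*{Res}_{s=0}\ \log\sum_\alpha C_\alpha(s)\,y^\alpha .\tag{2}$$

**Measures.** List the columns of $\alpha$ as $\rho_1,\dots,\rho_\ell$, and let $P$ have blocks of sizes $n(\rho_i)$. Define
$$\int f_S\,dm_\alpha=\int_{[M_P]^1}\ \sum_{Y\in\mathcal O_{\rho_1}\times\dots\times\mathcal O_{\rho_\ell}}(f_S\otimes1^S)_P(g^{-1}Yg)\,dg .$$
For nilpotent $\alpha$ this is $\mathrm{vol}([M_P]^1)\,(f_S\otimes 1^S)_P(0)$.

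**Weights.** Suppose $\alpha=\beta+\gamma$ with $\gamma=(\nu_p)$. Multiply the block $(p,i)$ of $Y_\alpha$ by $\varepsilon^{\nu_{p,i}}$, and let $W_\beta$ be the sum of the images. This is a coordinate subspace. The element $Y_\alpha$ induces $Y_\beta$ on it and $Y_\gamma$ on the quotient.

Write $x\in H(F_S)$ as $qk$, with $q$ preserving $W_\beta$ and $k\in K_S$. Let $\deg_\beta(x)$ be the logarithm of the modulus of $q$ on $W_\beta$.

Let $\alpha=\alpha_1+\dots+\alpha_r$. Such decompositions are always ordered and have nonzero terms. For $w\in\mathfrak S_r$ define $\mathbf h_w(x)\in\mathbb R^r$ by requiring that its coordinates numbered $w(1),\dots,w(j)$ add up to $\deg_{\alpha_{w(1)}+\dots+\alpha_{w(j)}}(x)$, for each $j$. These points form an orthogonal set in Arthur's sense. Put
$$\mathcal V_{\alpha_1,\dots,\alpha_r}(x^{-1}Y_\alpha x)=\lim_{\nu\to0}\sum_{w\in\mathfrak S_r}\frac{e^{-\langle\nu,\mathbf h_w(x)\rangle}}{\prod_{j<r}(\nu_{w(j)}-\nu_{w(j+1)})}.$$

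**Theorem B.** *Let $\alpha\ne0$ be any type, and let $S$ be large enough in terms of $\alpha$. Then $m_\alpha$ is an invariant measure on $\mathcal O_{\alpha,S}$, and the weights $\mathcal V$ are well-defined functions on this orbit. For every $f_S\in\mathcal S(\mathfrak s(F_S))$,*
$$J_\alpha(f_S\otimes1^S)=\sum_{r\ge1}\frac1{r!}\sum_{\alpha_1+\dots+\alpha_r=\alpha}a_{\alpha_1}\cdots a_{\alpha_r}\int_{\mathcal O_{\alpha,S}}f_S\,\mathcal V_{\alpha_1,\dots,\alpha_r}\,dm_\alpha ,\tag{3}$$
*and each integral converges absolutely. For nilpotent $\alpha$ it suffices that, outside $S$, the algebra $\Delta$ is split and $O_v$ is $\sigma$-stable.*

Every Schwartz function has the form $f_S\otimes1^S$ for large $S$. So Theorem B makes every term of (1) explicit.

The series in (2) factors over $p$. Hence $a_\alpha=0$ unless $\alpha$ is supported at one $p$. Also $a_\rho=1$ for a column $\rho$. For regular semisimple $\alpha$ only the decomposition into columns survives, and the weight is that of [Li, Theorem 9.2].

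**Corollary.** *In case (Lie), suppose $\Delta$ is split outside $S$. Let $\varphi_S\in C_c^\infty(H(F_S))$, extend it by zero, and put $f_S(Y)=\varphi_S(1+Y)$. The unipotent term of Arthur's trace formula for $GL_n(\Delta)$, at $T=0$ and at $\varphi_S\otimes1_{K^S}$, is the sum of the expressions (3) over the partitions of $n$.*

Indeed, under $Y\mapsto1+Y$ Arthur's unipotent kernel for $P$ becomes the sum of the nilpotent $k_{P,\alpha}$.

**Examples.** For nilpotent types write $\zeta=\zeta_z$ and $s\zeta(1+s)/\zeta^*(1)=1+c_0s+c_1s^2+\cdots$. Then (2) gives
$$a_{(2)}=\frac{c_0}2,\qquad a_{(3)}=\frac{c_0^2+c_1}3,\qquad a_{(4)}=\frac{c_0^3+3c_0c_1+c_2}4,$$
$$a_{(2,1)}=\frac{\zeta'(2)}{\zeta(2)},\qquad a_{(2,1,1)}=\frac{\zeta'(3)}{\zeta(3)},\qquad a_{(3,1)}=c_0\frac{\zeta'(2)}{\zeta(2)}+\frac{\zeta''(2)}{2\zeta(2)} .$$
For $\Delta=F$ these match the values stated in [W], except that [W] has $\zeta''(2)/\zeta(2)$ for the last. We check our value separately at the end of §6.

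### 1.4. Method and credit

We attach to $Y$ a suitable system of generators of its module, called a frame. Summing over frames gives a zeta integral that can be evaluated in two ways. It is an Euler product, and its expansion at $s=0$ is governed by products of the $J_\beta$.

Grouping terms by induced orbits was proposed by Hoffmann [Ho]. The convergence proof follows the method of [C2] and [FL], where Theorem A has group analogues. The weights are modelled on [C3], and the use of non-invariance to identify them goes back to [A3]. The shape of (2) is suggested by the counting of Higgs bundles over finite fields [CLa, Sc, Me]. Framings are a standard device in Donaldson–Thomas theory [JS].

## 2. Modules and frames

In case (GJ), adjoin $z^{1/2}$ to $R[1/z]$. The map $X\mapsto z^{1/2}\tau^{-1}$ identifies the result with $(\Delta\oplus\Delta\tau)\otimes_F F[z^{\pm1/2}]$. So in both cases $R[1/z]$ is an Azumaya algebra over $F[z^{\pm1}]$. An Azumaya algebra over an Artinian local ring is determined by its reduction. Therefore
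$$R/p^kR\cong M_{e_p}(\Lambda_p),$$
where $\Lambda_p$ is a truncated polynomial ring over $\Delta_p$ in a variable $\pi$. For $p\ne z$ the variable $\pi=p(z)$ is central. For $p=z$ the statement is immediate, with the skew variable $\pi=X$.

Finite $\Lambda_p$-modules are sums of cyclic ones and are classified by partitions. On a Jordan block with $p\neq z$, the element $\pi$ acts as $\varepsilon$ times a unit. This proves the classification stated in §1.2.

Write $\lambda_{\le i}=\lambda_1+\dots+\lambda_i$. We use three standard facts about $\Lambda_p$-modules:

- a cyclic submodule of maximal length is a direct summand;
- a submodule of an $i$-generated module is $i$-generated;
- an $i$-generated submodule of a module of type $\lambda$ has length at most $\lambda_{\le i}$.

Fix a finite set $\mathcal P$ of primes $p$ and an integer $N$. A module $V$ supported on $\mathcal P$ with $\dim_\Delta V\le N$ is a module over
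$$A=R\Big/\prod_{p\in\mathcal P}p^N=\prod_pM_{e_p}(\Lambda_p).$$
By Morita equivalence $V=\bigoplus_p V_p^{e_p}$, with $V_p$ a $\Lambda_p$-module. So an element $\boldsymbol\xi\in V^N$ is a family $\xi_{p,i}\in V_p$, with $1\le i\le Ne_p$.

**Definition.** If $V$ has type $(\lambda_p)$, we call $\boldsymbol\xi$ a *frame* when $\xi_{p,1},\dots,\xi_{p,i}$ generate a submodule of length $(\lambda_p)_{\le i}$ for all $p$ and $i$.

A frame generates $V$. Generators of the Jordan blocks, padded with zeros, form a *standard frame* $\mathbf e$.

Let $\mathcal U\subset GL_N(A)=\prod_p GL_{Ne_p}(\Lambda_p)$ be the group of upper unitriangular matrices. It is a unipotent $F$-group. It acts on $V^N$ on the right, commutes with module maps, and preserves frames.

Below, "generic" means outside the zero set of a nonzero polynomial in $\mathbb Q$-coordinates, of degree bounded in terms of $N$ and $\Delta$ alone.

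**Lemma 1.**

(a) *The frames of $V$ form one orbit under $\mathrm{Aut}(V)\times\mathcal U(F)$.*

(b) *Let $Y',Y''$ have types $\beta,\gamma$, where $\gamma=0$ is allowed. Put $Y_U=\begin{pmatrix}Y'&U\\0&Y''\end{pmatrix}$ and fix $\boldsymbol\xi''\in V_{n(\gamma)}^N$. For generic $U$, the element $Y_U$ has type $\beta+\gamma$. For generic $(U,\boldsymbol\xi')$, the pair $(\boldsymbol\xi',\boldsymbol\xi'')$ is a frame for $Y_U$ if and only if $\boldsymbol\xi''$ is a frame for $Y''$.*

(c) *$W_\beta$ is the only submodule of $Y_{\beta+\gamma}$ of type $\beta$ with quotient of type $\gamma$.*

*Proof.* We suppress $p$ from the notation.

(a) The submodule $\xi_1\Lambda$ is a direct summand. Using $\mathcal U(F)$, move the other $\xi_i$ into a complement. They form a frame of that complement, and we conclude by induction.

(b) Let $0\to W\to V\to V''\to0$ be exact, with types $\mu,\lambda,\nu$. For $\boldsymbol\xi\in V^N$ let $L_i$ be generated by $\xi_1,\dots,\xi_i$, and let $L_i''$ be its image in $V''$. Then
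$$\operatorname{length}(L_i\cap W)\le\mu_{\le i},\qquad \operatorname{length}L_i''\le\nu_{\le i}.\tag{4}$$
Taking $\boldsymbol\xi$ to be a frame gives $\lambda_{\le i}\le(\mu+\nu)_{\le i}$. Consider the condition
$$(*)\qquad \operatorname{length}L_i=(\mu+\nu)_{\le i}\quad\text{for all }i .$$
It holds exactly when $\lambda=\mu+\nu$ and $\boldsymbol\xi$ is a frame. By (4), it forces $\boldsymbol\xi''$ to be a frame.

Conversely, let $\boldsymbol\xi''$ be a frame. By (a) we may identify $(V'',\boldsymbol\xi'')$ with $(Y_\gamma,\mathbf eu)$. The extension $Y_{\beta+\gamma}$, with a standard frame lifting $\mathbf e$ and multiplied by $u$, satisfies $(*)$. So some $(U,\boldsymbol\xi')$ satisfies $(*)$.

Now $(*)$ says that certain linear maps, with images $L_i$, have their largest possible rank. Their entries are polynomials in $(U,\boldsymbol\xi')$ of bounded degree, because the primes that occur have bounded total degree. Hence $(*)$ holds generically.

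Applying this to any frame of $Y''$ gives the first assertion of (b). Together with the two implications just proved, this gives the second.

(c) Let $W$ be such a submodule. Equality holds in (4) for $\boldsymbol\xi=\mathbf e$, so $W\cap e_1\Lambda=e_1\pi^{\nu_1}\Lambda$. This is a cyclic summand of maximal length in $W$. Likewise the image of $e_1\Lambda$ is one in $V/W$. By induction, the image of $W$ in $V/e_1\Lambda$ is the standard submodule.

A complement of $W\cap e_1\Lambda$ in $W$ therefore has generators $e_i\pi^{\nu_i}+c_i$ for $i\ge2$, where $c_i\in e_1\Lambda$ is killed by $\pi^{\mu_i}$. As $\mu_i\le\mu_1$, we get $c_i\in e_1\pi^{\nu_1}\Lambda\subset W$. Thus $W=W_\beta$. ∎

Let $\alpha=\alpha_1+\dots+\alpha_r$. Let $P$ have blocks of sizes $n(\alpha_j)$, and put $Y_M=\mathrm{diag}(Y_{\alpha_j})$. A permutation matrix $\varsigma$ carries the flag $(W_{\alpha_1+\dots+\alpha_j})_j$ to the standard flag, in such a way that $Y^\circ=\varsigma Y_\alpha\varsigma^{-1}$ lies in $Y_M+\mathfrak u_P$.

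**Lemma 2.** *The centralizer $H_{Y^\circ}$ lies in $P$. For each place $v$, almost every point of $Y_M+\mathfrak u_P(F_v)$ is $P(F_v)$-conjugate to $Y^\circ$.*

*Proof.* The centralizer is the unit group of a finite-dimensional algebra. So its $F$-points are Zariski dense, and its $H^1$ vanishes over every field. The first claim now follows from Lemma 1(c).

Let $r=2$. By Lemma 1(b) and (c), the $P$-orbit of $Y^\circ$ meets $Y_M+\mathfrak u_P$ in a Zariski dense set. That set is locally closed, hence open. Its $F_v$-points are $P(F_v)$-conjugate to $Y^\circ$ because $H^1$ vanishes. The general case follows by induction on $r$, using the first claim. ∎

## 3. Estimates and proof of Theorem A

### 3.1. The framed kernel

Let $\alpha$ be supported on $\mathcal P$, with $n=n(\alpha)\le N$. Let $\phi$ be the product of the characteristic function of $\widehat O$ and the standard Gaussian, normalized to have integral $1$ on $\Delta\otimes\mathbb A$. View $\boldsymbol\xi\in V_n^N$ as an $n\times N$ matrix, and let $\phi_n(\boldsymbol\xi)$ be the product of $\phi$ over its entries. This function is $K$-invariant.

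Let $\Omega$ be a relatively compact fundamental domain for $\mathcal U(F)\backslash\mathcal U(\mathbb A)$. When $Y$ makes $V_n(\mathbb A)$ an $A$-module, put
$$\Psi(Y,\boldsymbol\xi)=f(Y)\int_\Omega\phi_n(\boldsymbol\xi u)\,du .$$
Note that the product $\boldsymbol\xi u$ depends on $Y$.

The function $\Psi$ extends to a Schwartz function of all $(Y,\boldsymbol\xi)$, depending continuously on $f$. To see this, use a linear section to lift $u$ and $u^{-1}$ to $\tilde u,\tilde u'\in M_N(R)\otimes\mathbb A$. Replace $\phi_n(\boldsymbol\xi u)$ by
$$\phi_n(\boldsymbol\xi\tilde u)\,\phi_n(\boldsymbol\xi-\boldsymbol\xi\tilde u\tilde u')/\phi_n(0).$$
We are then pulling back a Schwartz function by a polynomial map with a polynomial left inverse, uniformly for $u\in\Omega$.

For $P$ with blocks of sizes $n_1,\dots,n_r$ define
$$\Theta_{P,\alpha}(x)=|x|^{-N}\sum_{Y}\sum_{\boldsymbol\xi''}\iint\Psi\big(x^{-1}(Y+U)x,\ x^{-1}(\boldsymbol\xi',\boldsymbol\xi'')\big)\,d\boldsymbol\xi'\,dU .$$
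Here $Y$ and $U$ are as in $k_{P,\alpha}$. The variable $\boldsymbol\xi''$ runs over the frames of the last block $Y_r$, and $\boldsymbol\xi'$ runs over $V_{n-n_r}^N(\mathbb A)$. The function $\Theta_{P,\alpha}$ is left invariant under $M_P(F)N_P(\mathbb A)$.

Since $u$ acts unipotently and respects submodules,
$$\int\phi_n\big((\boldsymbol\xi',\boldsymbol\xi'')u\big)\,d\boldsymbol\xi'=\phi_{n_r}(\boldsymbol\xi''u).\tag{5}$$
In particular, $k_{P,\alpha}$ is given by the formula for $\Theta$ with an extra last block of size zero.

Let $\mathfrak S^P$ be a Siegel set relative to $P$, as in [Li, §2.2]. For $x\in\mathfrak S^P$ let $b=\mathrm{diag}(b_1,\dots,b_n)$ be its positive real diagonal component. Thus $b_j\gg b_{j'}$ when $j<j'$ lie in one block of $P$. Write $\delta_0=\delta_{P_0}(b)$.

**Lemma 3.** *Let $P'$ be obtained from $P$ by one more cut, after the index $i$. For some $\epsilon>0$ and all $x\in\mathfrak S^P$,*
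$$\sum_\alpha|k_{P,\alpha}|\ll\delta_0,\qquad \sum_\alpha|k_{P,\alpha}-k_{P',\alpha}|\ll\delta_0\,\frac{b_{i+1}}{b_i},$$
$$|\Theta_{P,\alpha}|\ll\delta_0\min(1,b_n),\qquad|\Theta_{P,\alpha}-k_{P,\alpha}|\ll\frac{\delta_0}{b_n},\qquad|\Theta_{P,\alpha}-\Theta_{P',\alpha}|\ll\delta_0\Big(\frac{b_{i+1}}{b_i}\Big)^{\epsilon}.\tag{6}$$
*The implied constants are bounded by continuous seminorms of $f$.*

*Proof.* We have $x\in N_P(\mathbb A)\,b\,\omega$ with $\omega$ in a fixed compact set. Absorbing $\omega$ into $f$ or $\Psi$, we may assume $x=b$.

View $(Y,\boldsymbol\xi)$ as an $n\times(n+1)$ array whose last column holds the rows of $\boldsymbol\xi$. Put $b_{n+1}=1$, and choose $\mathbb Q$-coordinates on each entry. Then $b^{-1}$ divides the real component of a coordinate in position $(j,j')$ by its *scale* $c=b_j/b_{j'}$.

Our function and its first derivatives are dominated by a product with one factor for each coordinate. Each factor is $(1+|\cdot|_\infty)^{-M}$ times the characteristic function of a compact open group of finite adèles, with $M$ as large as we like. This gives four elementary bounds.

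1. A summed coordinate contributes $O(\max(1,c))$, and an integrated one contributes $O(c)$.
2. If $c\ll1$, a coordinate summed over nonzero values contributes $O(c^M)$.
3. Suppose some summed coordinates all have scale $\gg L\ge1$. Replacing their sum by an integral costs $O(L^{-1})$ times the bound in 1. This is the error in a Riemann sum.
4. Restricting those coordinates to the zero set of a nonzero polynomial of bounded degree gives $O(L^{-1})$ times the bound in 1. This is the Schwartz–Zippel argument, by induction on the number of variables.

Bound 1 gives $\sum_\alpha|k_{P,\alpha}|\ll\delta_0$. It also gives $|\Theta_{P,\alpha}|\ll\delta_0\max(1,b_n^{-1})^C$, with $C$ independent of $M$.

Suppose $b_n\le1$. A frame generates its module. So in each term of $\Theta_{P,\alpha}$ there is a chain of distinct indices $n=j_0,j_1,\dots,j_m=n+1$ such that the summed entries in positions $(j_{l},j_{l+1})$ are all nonzero. Their scales have product $b_n$, so one of them is at most $b_n^{1/n}$. Bound 2 now gives the first estimate in (6).

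Next compare two kernels that differ by a cut after $i$. The case $i=n$ compares $\Theta_{P,\alpha}$ with $k_{P,\alpha}$. In the block being cut, call a position $(j,j')$ *lower* if $j>i\ge j'$, and *upper* if $j\le i<j'$.

By bound 2 we may discard the terms with a nonzero lower entry. Fix the summed entries that are neither upper nor lower. By Lemma 1(b), for generic upper entries the summation condition of the coarser kernel is equivalent to that of the finer one. Bound 4 disposes of the exceptions. Bound 3 then turns the sum over upper entries into an integral, which produces the finer kernel.

It remains to read off the errors. Put $L=b_i/b_{i+1}$; we may assume $L\ge1$.

For the kernels $k$, the upper scales are $\gg L$ and the lower ones are $\ll L^{-1}$. Each term concerns at most two types $\alpha$. This gives the summed estimate. The case $i=n$ is the same.

For the last estimate in (6), first suppose $b_n\le L^{-\epsilon}$. Then the first estimate in (6) applies to both kernels. Otherwise the upper scales are $\gg L^{1-\epsilon}$, and the error is $O(\delta_0L^{C\epsilon-1+\epsilon})$. Take $\epsilon=1/(C+2)$. ∎

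### 3.2. Truncation

We use Arthur's functions $H_P,\tau_P^Q,\hat\tau_P^Q,\Gamma_Q$ as in [Li, §§2, 5], with $H_0=H_{P_0}$. Given functions $\varphi_P$ on $M_P(F)N_P(\mathbb A)\backslash H(\mathbb A)$, put
$$\varphi_Q^T(x)=\sum_{P\subset Q}(-1)^{\dim\mathfrak a_P^Q}\sum_{\delta\in P(F)\backslash Q(F)}\hat\tau_P^Q(H_P(\delta x)-T)\,\varphi_P(\delta x),\qquad\varphi^T=\varphi^T_H .\tag{7}$$
Langlands' combinatorial lemma and the definition of $\Gamma_Q$ give
$$\varphi_H(x)=\sum_Q\sum_{\delta\in Q(F)\backslash H(F)}\tau_Q^H(H_Q(\delta x))\,\varphi_Q^0(\delta x),\tag{8}$$
$$\varphi^T(x)=\sum_Q\sum_{\delta\in Q(F)\backslash H(F)}\Gamma_Q(H_Q(\delta x)-T',T-T')\,\varphi_Q^{T'}(\delta x).\tag{9}$$

**Lemma 4.** *Let the $\varphi_P$ take values in $\mathbb C$ or $\ell^1$. Fix $B,\epsilon>0$, and let $0<\eta\le1$. Suppose that on $\mathfrak S^P\cap H(\mathbb A)^1$, for all $P$ and $P'$ as above,*
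$$|\varphi_P|\ll\eta\,\delta_0\,e^{B\|H_0\|},\qquad|\varphi_P-\varphi_{P'}|\ll\delta_0\,(b_{i+1}/b_i)^\epsilon .$$
*Then for each $T$ we have $\int_{[H]^1}|\varphi^T|\ll\eta^{\epsilon'}$, with $\epsilon'>0$ independent of $\eta$. The same holds with $H$ replaced by a standard Levi subgroup.*

*Proof.* Use (9) with $T'$ sufficiently regular. Expand $\varphi_Q^{T'}$ by Arthur's partition, as in [A1, §§6–7] or the proof of [Li, Theorem 4.2]. This bounds the integral by a finite sum of terms
$$\int_{P_1(F)\backslash H(\mathbb A)^1}\chi(x)\,\Big|\sum_{P_1\subset P\subset P_2}(-1)^{\dim\mathfrak a_P}\varphi_P(x)\Big|\,dx,\qquad P_1\subset P_2\subset Q .$$
Here $\chi$ is the product of $|\Gamma_Q|$ with Arthur's functions $F^{P_1}$ and $\sigma_{P_1}^{P_2}$, the latter taken relative to $Q$.

The function $\chi$ is bounded. By [A1, Corollary 6.2] and the compact support of $\Gamma_Q$, every point of its support has a representative in $\mathfrak S^{P_2}$ with
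$$\|H_0(x)\|\ll1+\max_i\log^+(b_i/b_{i+1}).$$
The maximum is over the cuts of $P_1$ that are not cuts of $P_2$.

If $P_1=P_2$, then $H_0(x)$ is bounded and the first hypothesis suffices. Otherwise pair the terms of the alternating sum along a cut achieving the maximum. The sum is then $O(\delta_0e^{-\epsilon_1\|H_0\|})$ for some $\epsilon_1>0$. It is also $O(\eta\,\delta_0e^{B\|H_0\|})$. A weighted geometric mean of the two bounds is $O(\eta^{\epsilon'}\delta_0e^{-\epsilon_1\|H_0\|/2})$. This is integrable, since the measure on the Siegel set has density $\delta_0^{-1}$. The proof for a Levi subgroup is identical. ∎

For $K$-invariant tempered distributions $I_j$ on $\mathfrak s_{n_j}$, define
$$(I_1\cdots I_r)(f)=(I_1\otimes\dots\otimes I_r)(f_Q),$$
where $Q$ has blocks of sizes $n_j$. This product is associative. Put $p_Q(T)=\int_{\mathfrak a_Q^H}\Gamma_Q(\cdot,T)$, which is a polynomial in $T$.

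*Proof of Theorem A.* Apply Lemmas 3 and 4 to the $\ell^1$-valued functions $(k_{P,\alpha})_\alpha$. This gives convergence and continuity in $f$, also for Levi subgroups.

Integrate (9) with $T'=0$, using the Iwasawa decomposition as in [Li, Theorem 5.2]. We get
$$\int_{[H]^1}k_\alpha^T=\sum_{\alpha_1+\dots+\alpha_r=\alpha}p_Q(T)\,(J_{\alpha_1}\cdots J_{\alpha_r})(f),$$
where $Q$ has blocks of sizes $n(\alpha_j)$. This is a polynomial in $T$.

A block triangular element lies in the same fibre $\mathfrak o$ as its block diagonal part. So Li's kernel is $k_{f,P,\mathfrak o}=\sum_{\mathcal O_\alpha\subset\mathfrak o}k_{P,\alpha}$. The remaining assertions follow from this and (1). ∎

The proof of [Li, Proposition 6.1] is the same computation and now applies unchanged. With $f^x(Y)=f(xYx^{-1})$ it gives
$$J_\alpha(f^x)=\sum_{\alpha_1+\dots+\alpha_r=\alpha}(J_{\alpha_1}\otimes\dots\otimes J_{\alpha_r})(f_{Q,x}).\tag{10}$$
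Here $f_{Q,x}$ is defined like $f_Q$, with the extra factor $p_Q(-H_Q(kx))$ in the integrand. Positive real scalars affect neither side, so (10) holds for all $x\in H(\mathbb A)$.

## 4. The zeta integral near $s=0$

Put
$$Z_\alpha(s)(f)=\int_{H(F)\backslash H(\mathbb A)}\Theta_{H,\alpha}(x)\,|x|^{-s}\,dx .$$
Put $\mathcal E_0=1$ and, writing $n_j=n(\alpha_j)$,
$$\mathcal E_\alpha(s)=\sum_{\alpha_1+\dots+\alpha_r=\alpha}\ \prod_{j=1}^r\frac{n_j}{s(n_1+\dots+n_j)}\ J_{\alpha_1}\cdots J_{\alpha_r}.$$

**Proposition 5.** *The integral $Z_\alpha(s)$ converges absolutely for small $s>0$. There are $K$-invariant tempered distributions $\mathcal B_\gamma(s)$, holomorphic near $s=0$, such that*
$$Z_\alpha(s)=\mathcal E_\alpha(s)+\sum_{\beta+\gamma=\alpha,\ \gamma\ne0}\mathcal E_\beta(s)\,\mathcal B_\gamma\big(n(\alpha)s\big).\tag{11}$$

*Proof.* For $t\in\mathbb R$ let $c_t$ be the positive real scalar with $\log|c_t|=nt$. Define the $K$-invariant distribution
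$$\theta_\alpha(t)(f)=\int_{[H]^1}\Theta_\alpha^0(c_tx)\,dx .$$
By Lemma 3, the functions $\varphi_P(x)=\Theta_{P,\alpha}(c_tx)-\mathbf 1_{t>0}\,k_{P,\alpha}(x)$ satisfy the hypotheses of Lemma 4. They do so uniformly in $t$, with $\eta$ exponentially small in $|t|$. Hence, for some $\epsilon>0$,
$$\theta_\alpha(t)=\mathbf 1_{t>0}\,J_\alpha+O(e^{-\epsilon|t|}).$$
It follows that
$$\mathcal B_\alpha(s)=n(\alpha)\int_{\mathbb R}\big(\theta_\alpha(t)-\mathbf 1_{t>0}J_\alpha\big)e^{-st}\,dt$$
is holomorphic near $0$.

Insert (8) into $Z_\alpha$. Let $Q$ have blocks of sizes $n_1,\dots,n_r$, and let $c=(c_{t_1},\dots,c_{t_r})\in M_Q(\mathbb A)$. By (5) and a change of variables,
$$\delta_Q(c)^{-1}\int_{[M_Q]^1}\int_K\Theta^0_{Q,\alpha}(cgk)\,dk\,dg=\sum\big(J_{\alpha_1}\cdots J_{\alpha_{r-1}}\theta_{\alpha_r}(t_r)\big)(f).$$
The sum is over the decompositions of $\alpha$ with $n(\alpha_j)=n_j$.

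By Lemma 4 for $M_Q$, the same expression with an absolute value inside the integral is $O(\min(1,e^{\epsilon t_r}))$. So for small $s>0$ we have, with absolute convergence,
$$Z_\alpha(s)=\sum_{\alpha_1+\dots+\alpha_r=\alpha}\int_{t_1>\dots>t_r}J_{\alpha_1}\cdots J_{\alpha_{r-1}}\theta_{\alpha_r}(t_r)\,e^{-s\sum n_jt_j}\prod_j n_j\,dt_j .$$
Integrating over $t_1,\dots,t_{r-1}$ produces the factors $n_j/(s(n_1+\dots+n_j))$ for $j<r$. The remaining integral is
$$n_r\int_{\mathbb R}\theta_{\alpha_r}(t)e^{-snt}\,dt=\frac{n_r}{sn}J_{\alpha_r}+\mathcal B_{\alpha_r}(ns).$$
This proves (11). ∎

In particular, $Z_\alpha$ is meromorphic near $0$, with a pole of order at most $\ell(\alpha)$.

## 5. The Euler product

Fix a type $\alpha_0$. Take $\mathcal P$ to be its support and $N=n(\alpha_0)$. From now on all types are summands of $\alpha_0$.

Choose a standard frame $\mathbf e_{\alpha_0}$. Its image in $V/W_{\alpha_0-\alpha}$ is a standard frame $\mathbf e_\alpha$ of $Y_\alpha$. Fix maximal orders $O_p\subset\Delta_p$, with $O_z=O$. We call $S$ *large enough* if the following hold for all $v\notin S$:

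- $O_v$ is $\sigma$-stable, and $\mathbf e_{\alpha_0}$ generates the lattice $O_v^N$ over $O_v[X]$;
- each $\Delta_p$ with $p\in\mathcal P$ is split above $v$;
- the image of $O_v[X]$ in $A\otimes F_v$ is $\prod_p M_{e_p}(O_{p,v}[\pi])$.

These conditions hold for almost all $v$. For nilpotent $\alpha_0$ they reduce to those in Theorem B.

We restrict global distributions to functions $f_S\otimes1^S$, and give $O_v$ volume $1$ for $v\notin S$. Restriction is then compatible with products of distributions.

### 5.1. Measures and weights

Let $\mathcal W_\alpha$ be the space of continuous $K_S$-invariant functions $w$ on $\mathcal O_{\alpha,S}$ such that $|w|^qm_\alpha$ is tempered for all $q\ge1$. By Hölder's inequality it is closed under pointwise multiplication.

**Lemma 6.**

(a) *The measure $m_\alpha$ is a nonzero tempered invariant measure on $\mathcal O_{\alpha,S}$, independent of the order of the columns.*

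(b) *For $w\in\mathcal W_\beta$ and $w'\in\mathcal W_\gamma$ there is $w*w'\in\mathcal W_{\beta+\gamma}$ with*
$$(wm_\beta)(w'm_\gamma)=(w*w')\,m_{\beta+\gamma},\qquad (w*w')(Y_{\beta+\gamma})=w(Y_\beta)\,w'(Y_\gamma).$$

*Proof.* (a) A column $\rho$ is not a sum of two nonzero types, so $k_{P,\rho}=0$ for $P\ne H$. Thus $m_\rho=J_\rho$. This is a nonzero positive invariant measure on $\mathcal O_{\rho,S}$, and it is tempered by Theorem A.

By definition $m_\alpha=m_{\rho_1}\cdots m_{\rho_\ell}$. It is invariant because $M_P$ acts on $\mathfrak u_P$ with modulus $\delta_P$. It is carried by $\mathcal O_{\alpha,S}$ by Lemma 2. Reordering the columns therefore multiplies it by a constant.

To find the constant, test on $f_n(Y)=\prod_{i,j}\psi(Y_{ij})$. At finite places let $\psi$ be the characteristic function of a large $O_v$-bimodule lattice in $\mathfrak s_1(F_v)$. At infinite places let it be the Gaussian of a metric compatible with the involution acting on both sides. Then $f_n$ is $K_S$-invariant, and
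$$(f_n)_P=\Big(\int\psi\Big)^{\sum_{i<j}n_in_j}\ f_{n_1}\otimes\dots\otimes f_{n_\ell}.$$
So $m_\alpha(f_n)$ is positive and independent of the order, and the constant is $1$.

(b) Use the notation of Lemma 2, with $r=2$. Write $x=qk$, where $k\in K_S$ and $q\in P(F_S)$ has diagonal blocks $q_1,q_2$. Put
$$(w*w')(x^{-1}Y^\circ x)=w(q_1^{-1}Y_\beta q_1)\,w'(q_2^{-1}Y_\gamma q_2).$$
This is well defined and continuous because $H_{Y^\circ}\subset P$. The first identity follows from Lemma 2 and $m_\beta m_\gamma=m_{\beta+\gamma}$. Applying it to $|w|^q$ and $|w'|^q$ shows that $w*w'\in\mathcal W_{\beta+\gamma}$. The second identity holds because $\varsigma\in K_S$. ∎

### 5.2. Local integrals

Let $\Gamma\subset H\times\mathcal U$ be the stabilizer of $(Y_\alpha,\mathbf e_\alpha)$. It injects into $\mathcal U$, because a frame generates $V$. So $\Gamma$ is unipotent.

By Lemma 1, the orbit of $\mathbf e_\alpha$ under $H_{Y_\alpha}\times\mathcal U$ is Zariski open in $V^N$. Its $F_v$-points form one orbit, since $\Gamma$ is unipotent. Hence the formula
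$$D(x^{-1}Y_\alpha x,\ x^{-1}\mathbf e_\alpha u)=|x|^{-1}$$
defines a function almost everywhere on $\mathcal O_{\alpha,S}\times V^N(F_S)$. Put
$$\omega_\alpha(Y,s)=\int_{V^N(F_S)}D(Y,\boldsymbol\xi)^s\,\phi_n(\boldsymbol\xi)\,d\boldsymbol\xi ,$$
where $\phi_n\,d\boldsymbol\xi$ is a probability measure.

**Lemma 7.** *The function $\omega_\alpha(Y,s)$ is holomorphic near $s=0$. Its Taylor coefficients are continuous and $K_S$-invariant in $Y$. There is a power series $G$, independent of $\alpha$, with*
$$G(0)=1,\qquad\omega_\alpha(Y_\alpha,s)=G\big((s\,\alpha(\rho))_\rho\big).$$

*Proof.* Multiplication by $\pi^{j-1}$ identifies $V_p\pi^{j-1}/V_p\pi^j$ with $(V/W_{\alpha-\rho})_p$, where $\rho$ is the $j$-th column of $\lambda_p$. So for $g\in H_{Y_\alpha}(F_S)$,
$$|g|=\prod_\rho\big|g\text{ on }V/W_{\alpha-\rho}\big|^{\alpha(\rho)}.\tag{12}$$
Let $\boldsymbol\xi_\rho$ be the image of $\boldsymbol\xi$ in $(V/W_{\alpha-\rho})^N$. Writing $\boldsymbol\xi=g\mathbf e_\alpha u$, we obtain
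$$D(Y_\alpha,\boldsymbol\xi)=\prod_\rho D(Y_\rho,\boldsymbol\xi_\rho)^{\alpha(\rho)}.$$

If $\rho$ has height $h$ at $p$, then $D(Y_\rho,\boldsymbol\xi)$ is the $e_p$-th power of the modulus of the square matrix $(\xi_{p,1},\dots,\xi_{p,h})$. Small negative powers of it are therefore tempered. The regularity claims now follow from
$$\omega_\alpha(x^{-1}Y_\alpha x,s)=|x|^{-N-s}\int D(Y_\alpha,\boldsymbol\xi)^s\,\phi_n(x^{-1}\boldsymbol\xi)\,d\boldsymbol\xi .$$

On the module of $\alpha_0$ define
$$G((s_\rho))=\int\prod_\rho D(Y_\rho,\boldsymbol\xi_\rho)^{s_\rho}\,\phi_N(\boldsymbol\xi)\,d\boldsymbol\xi .$$
The coordinate projection onto the module of $\alpha$ carries $\phi_N\,d\boldsymbol\xi$ to $\phi_n\,d\boldsymbol\xi$. This gives the last claim. ∎

**Proposition 8.** *There is a constant $\kappa_\alpha>0$ such that, for small $s>0$,*
$$Z_\alpha(s)(f_S\otimes1^S)=\kappa_\alpha\,C_\alpha(s)\int f_S(Y)\,\omega_\alpha(Y,s)\,dm_\alpha(Y).$$

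*Proof.* We may assume $f_S\ge0$. By Lemma 1(a), the sum defining $\Theta_{H,\alpha}$ is over one orbit of $(H\times\mathcal U)(F)$. Unfolding gives
$$Z_\alpha(s)(f)=\int_{\Gamma(\mathbb A)\backslash(H\times\mathcal U)(\mathbb A)}f(x^{-1}Y_\alpha x)\,\phi_n(x^{-1}\mathbf e_\alpha u)\,|x|^{-N-s}\,dx\,du .$$
This is a product of local integrals.

The measure $D^{-N}dm_\alpha\,d\boldsymbol\xi$ is invariant under $(H\times\mathcal U)(F_S)$. By uniqueness of invariant measures, the factor at $S$ is a constant times $\int f_S\,\omega_\alpha\,dm_\alpha$.

It remains to show that the factor $Z_v(s)$ at $v\notin S$ is a constant times the Euler factor of $C_\alpha(s)$. The product of these constants then converges, because both Euler products converge to nonzero limits.

*Reduction to nilpotent types.* Up to a constant,
$$Z_v(s)=\int_{\Gamma(F_v)\backslash\mathcal U(F_v)}\ \sum_{L:\ \mathbf e_\alpha u\in L^N}\mathrm{vol}(L)^{-N-s}\,du ,$$
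where $L$ runs over the $O_v[X]$-stable lattices in $V(F_v)$.

By the conditions on $S$, these are the lattices $\bigoplus_p L_p^{e_p}$ with $L_p\subset V_p(F_v)$ stable under $O_{p,v}[\pi]$. We have $\mathrm{vol}(L)=\prod_p\mathrm{vol}(L_p)^{e_p}$, where the lattices generated by the standard frames have volume $1$. The groups $\mathcal U$ and $\Gamma$ also factor over $p$.

So $Z_v(s)$ is a product over $p$ of the analogous integrals for the nilpotent operator $\pi$ on the $\Delta_p$-space $V_p$, with $(N,s)$ replaced by $(Ne_p,e_ps)$. For $p\neq z$ this is case (Lie) over the centre of $\Delta_p$. We may therefore assume that $\alpha$ is nilpotent, given by a partition $\lambda$.

*The nilpotent case.* Put $h_j=\lambda'_j$, and let $P$ have blocks of sizes $h_\ell,\dots,h_1$. By Lemma 2, $f\mapsto f_P(0)$ is an invariant measure on the local orbit. So, arguing as at $S$, $Z_v(s)$ is proportional to the expectation of $D(U,\boldsymbol\xi)^s$, where $U\in\mathfrak u_P(O_v)$ and $\boldsymbol\xi\in V^N(O_v)$ are uniformly distributed.

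The number $D(U,\boldsymbol\xi)$ is the modulus of the matrix with columns $\xi_i\pi^{j-1}$, for $(i,j)\in\lambda$. Indeed both sides transform in the same way under $H$, and both equal $1$ at $(Y_\alpha,\mathbf e_\alpha u)$.

This matrix is block triangular, with diagonal blocks $D_j$ of size $h_j$. The block $D_1$ is uniform. The block $D_{j+1}$ consists of the first $h_{j+1}$ columns of $U_j\sigma(D_j)$, where the superdiagonal blocks $U_j$ of $U$ are independent and uniform.

Write $D_j=k_jB_j$, with $k_j\in GL_{h_j}(O_v)$ and $B_j$ upper triangular. Then
$$D_{j+1}=G_{j+1}\,\sigma(B_j').$$
Here $B'_j$ is the top left corner of $B_j$ of size $h_{j+1}$, and $G_{j+1}$ consists of the first $h_{j+1}$ columns of $U_j\sigma(k_j)$. The square matrices $G_1=D_1,G_2,\dots$ are independent and uniform.

Let $g_{ij}$ be the modulus of the $i$-th diagonal entry of the triangular factor of $G_j$. The $i$-th diagonal entry of $B_j$ has modulus $g_{i1}\cdots g_{ij}$. Hence
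$$D=\prod_{(i,j)\in\lambda}g_{ij}^{\,\lambda_i-j+1}.$$

Finally use Hermite normal forms. A coset $GL_h(O_v)G$ of nonsingular integral matrices is determined by left ideals $I_1,\dots,I_h$ of finite index, generated by the diagonal entries, together with $i-1$ elements of $O_v/I_i$ for each $i$. Its measure is proportional to $\prod_i[O_v:I_i]^{-h}$. So the expectation of $\prod_ig_{ij}^{s_i}$ is proportional to
$$\prod_{i=1}^{h_j}\zeta_v(h_j-i+1+s_i),\qquad\text{where }\ \zeta_v(s)=\sum_I[O_v:I]^{-s}.$$
Since $O_v$ is a product of matrix rings, the same count over its centre shows that $\zeta_v$ is the Euler factor of $\zeta_p$. Taking $s_i=(\lambda_i-j+1)s$ and multiplying over $j$ finishes the proof. ∎

## 6. Proof of Theorem B

Only the bottom box of each column contributes a pole to $C_\alpha$. It follows that
$$C_\alpha(s)=\frac{s^{-\ell(\alpha)}}{\prod_\rho\alpha(\rho)!}\,\big(1+O(s)\big).\tag{13}$$

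**Step 1: $J_\alpha=w_\alpha m_\alpha$ for some $w_\alpha\in\mathcal W_\alpha$.**

Let $f_S\ge0$. By Propositions 5 and 8 and by (13), the integral
$$\iint f_S\,\phi_n\,D^s\,d\boldsymbol\xi\,dm_\alpha$$
converges for small $s>0$ and extends holomorphically to $s=0$. It is the Laplace transform of a positive measure. By Landau's theorem it therefore converges in a neighbourhood of $0$. So $\log D$ has finite moments of all orders.

Every Schwartz function is dominated by a nonnegative one, and a positive measure that integrates all Schwartz functions is tempered. By Jensen's inequality and Lemma 7, the Taylor coefficients of $\omega_\alpha$ thus lie in $\mathcal W_\alpha$. Hence the Laurent coefficients of $Z_\alpha$ lie in $\mathcal W_\alpha m_\alpha$.

We claim that $J_\alpha$ and all Taylor coefficients of $\mathcal B_\alpha$ lie in $\mathcal W_\alpha m_\alpha$. We argue by induction on $\ell(\alpha)$. By (11), the difference
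$$Z_\alpha(s)-s^{-1}J_\alpha-\mathcal B_\alpha(ns)$$
is built from products of such distributions for proper summands of $\alpha$. By Lemma 6(b), its Laurent coefficients lie in $\mathcal W_\alpha m_\alpha$. Comparing coefficients proves the claim.

**Step 2: $w_\alpha(Y_\alpha)=a_\alpha$.**

Let $\mathcal R$ be the finite-dimensional algebra with basis $y^\alpha$, where $\alpha$ runs over the summands of $\alpha_0$ and all other monomials are set to zero. It has commuting derivations given by $\partial_\rho y^\alpha=\alpha(\rho)y^\alpha$. Put
$$\partial=\sum_\rho n(\rho)\partial_\rho,\qquad \mathbf a=\sum_{\alpha\ne0}w_\alpha(Y_\alpha)\,y^\alpha,\qquad\mathcal L=e^{\mathbf a/s}\,\mathcal R[[s]]\subset\mathcal R((s)).$$

Each $s\partial_\rho$ preserves $\mathcal L$, because
$$s\partial_\rho(e^{\mathbf a/s}h)=e^{\mathbf a/s}(h\,\partial_\rho\mathbf a+s\,\partial_\rho h).$$
As $\mathcal L$ is $s$-adically closed, every formal power series in the operators $s\partial_\rho$ preserves it.

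Now evaluate the densities in (11) at $Y_\alpha$. By Lemma 6(b) this evaluation is multiplicative. By definition,
$$s\,n(\alpha)\,\mathcal E_\alpha=\sum_{\beta+\gamma=\alpha,\ \gamma\neq0}\mathcal E_\beta\,n(\gamma)J_\gamma .$$
So the generating series $\mathcal E$ of the values of the $\mathcal E_\alpha$ satisfies $s\,\partial\mathcal E=\mathcal E\,\partial\mathbf a$. Hence $\mathcal E=e^{\mathbf a/s}$.

Put $\kappa_0=1$ and $\mathbf C=\sum_\alpha\kappa_\alpha C_\alpha(s)y^\alpha$. By Lemma 7 and Proposition 8, equation (11) becomes
$$G\big((s\partial_\rho)_\rho\big)\,\mathbf C=e^{\mathbf a/s}+\sum_{j\ge0}(s\partial)^j\big(e^{\mathbf a/s}\,\mathbf b_j\big).$$
Here $\mathbf b_j\in\mathcal R$ collects the values of the $j$-th Taylor coefficients of the $\mathcal B_\gamma$.

The right side lies in $\mathcal L$. Applying the power series $1/G$ gives
$$\mathbf C=e^{\mathbf a/s}h,\qquad h\in\mathcal R[[s]].$$
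The coefficient of $y^0$ in $h$ is $1$.

Compare the coefficients of $s^{-\ell(\alpha)}y^\alpha$ on the two sides. We have $w_\rho=1$ for every column $\rho$, so on the right this coefficient is $1/\prod_\rho\alpha(\rho)!$. By (13), it follows that $\kappa_\alpha=1$. Therefore
$$\log\sum_\alpha C_\alpha(s)y^\alpha=\frac{\mathbf a}s+\log h ,$$
and $\log h$ has no pole. By (2), $w_\alpha(Y_\alpha)=a_\alpha$.

**Step 3: the weight on the whole orbit.**

Fix $x\in H(F_S)$. The left side of (10) has density $Y\mapsto w_\alpha(x^{-1}Yx)$ with respect to $m_\alpha$.

As in Lemma 6(b), the term of $(\alpha_1,\dots,\alpha_r)$ on the right side has density
$$(w_{\alpha_1}*\dots*w_{\alpha_r})(Y)\ p_Q(-H_Q(kx)).$$
Here $k\in K_S$ is any element such that $kYk^{-1}$ is $Q(F_S)$-conjugate to $Y^\circ$.

All these densities are continuous, so we may evaluate at $Y=Y_\alpha$. There we can take $k=\varsigma$. By Step 2,
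$$w_\alpha(x^{-1}Y_\alpha x)=\sum_{\alpha_1+\dots+\alpha_r=\alpha}a_{\alpha_1}\cdots a_{\alpha_r}\ p_Q\big(-H_Q(\varsigma x)\big).$$

The vector $H_Q(\varsigma x)$ is $\mathbf h_{\mathrm{id}}(x)$. By [A2, §§2 and 6], the volume function of an orthogonal set $(X_Q)$, where $Q$ runs over the parabolic subgroups with a given Levi factor, equals $\sum_Qp_Q(X_Q)$. With our measures the coroot lattices have covolume $1$. Averaging over the $r!$ reorderings of $(\alpha_1,\dots,\alpha_r)$ therefore gives
$$w_\alpha=\sum_{r\ge1}\frac1{r!}\sum_{\alpha_1+\dots+\alpha_r=\alpha}a_{\alpha_1}\cdots a_{\alpha_r}\,\mathcal V_{\alpha_1,\dots,\alpha_r}.\tag{14}$$

**Step 4: each weight is well defined and integrable.**

The weight $\mathcal V_{\alpha_1,\dots,\alpha_r}$ is a polynomial in the differences $\mathbf h_w-\mathbf h_{w'}$. It is therefore a polynomial in the second differences
$$\deg_{\beta+\rho+\rho'}-\deg_{\beta+\rho}-\deg_{\beta+\rho'}+\deg_\beta,\tag{15}$$
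where $\rho,\rho'$ are columns.

Let $g\in H_{Y_\alpha}(F_S)$. Applying (12) to the quotients $V/W_\beta$ shows that $\deg_\beta(gx)-\deg_\beta(x)$ is additive in $\beta$. So (15), and hence $\mathcal V$, is a function on $\mathcal O_{\alpha,S}$.

For the type $\rho+\rho'$, formula (14) reads
$$w_{\rho+\rho'}=a_{\rho+\rho'}+c\,\mathcal V_{\rho,\rho'},\qquad \mathcal V_{\rho,\rho'}=\deg_{\rho+\rho'}-\deg_\rho-\deg_{\rho'},$$
with $c=1$ or $c=\frac12$. Thus $\mathcal V_{\rho,\rho'}\in\mathcal W_{\rho+\rho'}$.

The function (15) is $1*\mathcal V_{\rho,\rho'}*1$, so it lies in $\mathcal W_\alpha$ by Lemma 6(b). Since $\mathcal W_\alpha$ is an algebra, every $\mathcal V_{\alpha_1,\dots,\alpha_r}$ lies in $\mathcal W_\alpha$. So each integral in (3) converges absolutely, and (3) follows from Step 1 and (14). ∎

**Remark (a check on $a_{(3,1)}$).** Take $\Delta=F$. Removing a finite place $v$ from $S$ must replace $a_\lambda$ by the mean of $w_\lambda$ over the integral points of the $v$-adic orbit.

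Let $x_1,\dots,x_4$ be independent and uniform in $O_v$. Put $B=\log|x_1|$, $A=\log\|(x_1,x_2)\|$ and $A'=\log\|(x_3,x_4)\|$. Computing the $\deg_\beta$ on $\mathfrak u_P(O_v)$, for $P$ with blocks of sizes $1,1,2$, gives
$$w_{(3,1)}=a_{(3,1)}+a_{(2,1)}(A'+B)+a_{(2)}(A+A')+\tfrac14\big((A+A'+B)^2-2A^2-B^2\big).$$
With the values in §1.3, the mean is exactly $c_0\zeta'(2)/\zeta(2)+\zeta''(2)/(2\zeta(2))$ with the Euler factor at $v$ restored. The value $\zeta''(2)/\zeta(2)$ fails this test for our weights, because the mean involves $a_{(2)}=c_0/2$.
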